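# Non-ergodic pseudo-Anosov maps on compact character varieties: arbitrary rank and closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forni, Goldman, Lawton and Matheus found a hyperbolic mapping class of the once-punctured torus that is not ergodic on some relative SU(3)-character variety, and asked about SU(n). We prove that such a mapping class exists for every n and every non-central boundary condition that admits no reducible representation. The same holds for every compact, simply connected, simple group and every generic regular boundary condition. For these groups we also construct non-ergodic pseudo-Anosov classes on every closed orientable surface of genus at least two. For SU(2) this solves a problem of Goldman.

## 1. Introduction

Throughout, $G$ is a compact, connected, simply connected, simple Lie group. For a conjugacy class $C\subset G$, the relative character variety of the once-punctured torus is
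$$X_C=\{(A,B)\in G^2: ABA^{-1}B^{-1}\in C\}/G .$$
For the closed orientable surface $\Sigma_g$ put $X(\Sigma_g,G)=\mathrm{Hom}(\pi_1\Sigma_g,G)/G$. A representation is *good* if its centralizer is the centre of $G$. The good classes form a symplectic manifold on which the mapping class group acts symplectically [Go1, GHJW]. Ergodicity refers to the symplectic measure.

### Known results

The mapping class group is ergodic on $X(\Sigma_g,G)$ [Go3, PX], and so is the Torelli group [FM, Bo]. The group $SL(2,\mathbb Z)$ is ergodic on $X_C$ for $SU(2)$ and $SU(3)$ [Go3, GLX]. For a single mapping class, the best results I know are the following (see also the survey [CMS]).

* For $SU(2)$, every hyperbolic element of $SL(2,\mathbb Z)$ is non-ergodic on some $X_C$. This is due to Brown [Br1], with a gap filled in [FGLM].
* For $SU(3)$, Forni, Goldman, Lawton and Matheus [FGLM] show by computer that the cat map is non-ergodic on some $X_C$ with real boundary trace near $-1$. They ask about $SU(n)$ for $n\ge4$.
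* Goldman [Go4, Problem 2.8] asks for a pseudo-Anosov class of a closed surface that is not ergodic on the $SU(2)$-character variety; compare [Br2]. Saadi [Sa] found one on the non-orientable surface of genus four. His theorem for $\Sigma_2$ concerns the representation variety, and its invariant function does not descend to the character variety.

### New results

Let $T$ be a maximal torus and $c\in C\cap T$. The class $C$ is *regular* if $\alpha(c)\neq1$ for every root $\alpha$. It is *generic* if $\lambda(c)\ne1$ for every Weyl conjugate $\lambda$ of a fundamental weight. The generic regular classes form the complement of finitely many hyperplanes in the Weyl alcove.

For $SU(n)$, generic means that no non-empty proper subfamily of the eigenvalues has product $1$. Equivalently, $X_C$ contains no reducible representation.

Say that a map *has KAM tori* if it has a family of invariant Lagrangian tori whose union has positive, but not full, measure. Such a map is not ergodic.

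**Theorem A.** *Let $C$ be generic. Assume that $C$ is regular, or that $G=SU(n)$ and $C$ is not central. Then some hyperbolic element of $SL(2,\mathbb Z)$ has KAM tori on $X_C$. If $C$ is regular, the same element has KAM tori on $X_{C'}$ for all $C'$ near $C$.*

**Theorem B.** *For every $g\ge2$, some pseudo-Anosov class of $\Sigma_g$ has KAM tori on $X(\Sigma_g,G)$. It can be chosen in any given term of the derived series of the Torelli group.*

Theorem A extends [FGLM, Theorem 1.1] from $SU(3)$ to all $G$, and from some boundary class to an explicit open set of classes of full measure. For $SU(3)$ it covers every non-central class with non-real trace. Central classes must be excluded, since $X_C$ is a point for a generic central class of $SU(n)$. Theorem B solves Goldman's problem in every genus $g\geq 2$.

Our mapping classes are not explicit, and in Theorem A they depend on $C$. We make no claim about the cat map, about all hyperbolic elements, or about non-generic classes.

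The proofs use no computer and no Birkhoff normal form. After a rescaling, long words in Dehn twists converge to Hamiltonian flows. We show that an integrable twist map arises in this way, and apply the classical KAM theorem to the approximating words. For related uses of near-identity elements in groups of diffeomorphisms, see [Gh, RR].

## 2. Reachable Hamiltonians

Let a group $\Gamma$ act symplectically on $(M^{2d},\omega)$, and let $\Omega$ be open in $(\mathbb R^{2d},\omega_0)$. A *scaling* is a family of open embeddings $\kappa_\varepsilon:\Omega_\varepsilon\to M$, with $\Omega_\varepsilon\subset\Omega$, such that:

* $\kappa_\varepsilon^*\omega$ is a constant multiple of $\omega_0$;
* each compact subset of $\Omega$ lies in $\Omega_\varepsilon$ for small $\varepsilon$.

For $\psi\in\Gamma$ write $\psi_\varepsilon=\kappa_\varepsilon^{-1}\psi\kappa_\varepsilon$, where defined. This map preserves $\omega_0$.

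A diffeomorphism $\Phi$ between open subsets of $\Omega$ is *approximable* if the following holds for every compact $K$ in its domain, every $k$ and every $\eta>0$. For all sufficiently small $\varepsilon$ there is $\psi\in\Gamma$, depending on $\varepsilon$, such that $\psi_\varepsilon$ is defined on $K$ and $\|\psi_\varepsilon-\Phi\|_{C^k(K)}<\eta$. Compositions and inverses of approximable maps are approximable.

A function $H\in C^\infty(\Omega)$ is *reachable* if all its local flow maps $\varphi_H^s$ are approximable. Let $\mathcal L(\Gamma)$ be the set of reachable functions. We use the topology of $C^\infty$ convergence on compact sets.

**Lemma 1.** *$\mathcal L(\Gamma)$ is a closed Lie subalgebra of $C^\infty(\Omega)$, and $\{\mathcal L(\Gamma),\mathcal L(\Gamma)\}\subset\mathcal L([\Gamma,\Gamma])$.*

*Proof.* Stability under real scalars is clear. Closedness follows from the continuous dependence of flows on vector fields. As $n\to\infty$, the maps
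$$\big(\varphi_H^{s/n}\varphi_{H'}^{s/n}\big)^n\qquad\text{and}\qquad\big[\varphi_H^{\sqrt{s/n}},\varphi_{H'}^{\sqrt{s/n}}\big]^n\quad(s>0)$$
converge to the time-$s$ maps of $H+H'$ and of $\pm\{H,H'\}$. Convergence is uniform on compact subsets of the domains, because the one-step errors are $O(n^{-2})$ and $O(n^{-3/2})$. Applying this to the prolongations of the flows to $k$-jets gives $C^k$ convergence. Now fix $n$ large and then take $\varepsilon$ small. In the second case the approximating element is a power of a commutator. ∎

Let $(\vartheta_j,I_j)$, with $I_j=(x_j^2+y_j^2)/2$, be the angles and actions on $\mathbb R^{2d}$. An *annulus* is a set $\mathcal A=\{I\in D\}$, where $D\subset(0,\infty)^d$ is a closed ball.

**KAM theorem** ([Pö]; for maps, [Do, Sh]). *Let $P$ be a non-degenerate quadratic form on $\mathbb R^d$. There are $k$ and $\eta>0$ with the following property. Every smooth exact symplectic embedding of $\mathcal A$ that is $\eta$-close in $C^k$ to*
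$$(\vartheta,I)\mapsto(\vartheta+\nabla P(I),I)\tag{1}$$
*has invariant Lagrangian tori in $\mathcal A$ whose union has positive measure.*

Let $\mathbb B$ be the closed unit ball. A symplectic map defined on all of $\mathbb B$ is exact. This gives:

**Lemma 2.** *Suppose a symplectic embedding $\Phi:\mathbb B\to\mathbb R^{2d}$ has the form (1) on an annulus in $\mathbb B$, with $P$ non-degenerate. Then, for some $k$, every smooth symplectic embedding sufficiently $C^k$-close to $\Phi$ has a positive-measure union of invariant Lagrangian tori in $\mathbb B$.*

If such an embedding represents $\psi\in\Gamma$ in a chart, then $\psi$ has KAM tori, since the complement of the ball has positive measure.

## 3. Notation and Coxeter elements

Fix an invariant inner product on $\mathfrak g$, extended bilinearly to $\mathfrak g_{\mathbb C}$. Write $\mathfrak g=\mathfrak t\oplus\mathfrak m$ orthogonally. Let $r$ be the rank and $\Delta$ the set of roots. We regard a weight $\lambda$ both as a vector of $\mathfrak t$ and as a character, with $\lambda(e^\xi)=e^{i\langle\lambda,\xi\rangle}$.

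For a smooth real class function $f$, define $\nabla f:G\to\mathfrak g$ by $\frac{d}{ds}\big|_0 f(e^{s\xi}B)=\langle\xi,\nabla f(B)\rangle$. We use Goldman's theorem [Go2]: for a simple closed curve $\gamma$, the Hamiltonian flow of $f(\rho(\gamma))$ cuts along $\gamma$ and reglues by $\exp(s\nabla f(\rho(\gamma)))$.

Let $w\in N(T)$ lift the Coxeter element $s_1\cdots s_r$, whose order is $h$. The following facts are classical [Ko; Bk, Ch. VI, §1.11].

**Lemma 3.**

1. *$1-w$ is invertible on $\mathfrak t$. Hence $y\mapsto w^{\pm1}yw^{\mp1}y^{-1}$ maps $T$ onto $T$.*
2. *$w$ has $r$ orbits on $\Delta$, each of size $h$ and with sum zero. For each root $\alpha$, the vector $\hat\alpha=(1-w)^{-1}\alpha$ is a Weyl conjugate of a fundamental weight.*
3. *There are root vectors with $\mathrm{Ad}_we_\alpha=e_{w\alpha}$. The fixed space of $\mathrm{Ad}_w$ in $\mathfrak g_{\mathbb C}$ is spanned by the orbit sums $\sum_{\alpha\in O}e_\alpha$. In particular $w$ is regular and has finite order.*

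*Proof.* We quote (1) and the orbit structure in (2). The orbit sums vanish by (1). The orbits are represented by the roots $s_1\cdots s_{i-1}\alpha_i$, and these equal $(1-w)\varpi_i$, where the $\varpi_i$ are the fundamental weights. This gives the rest of (2).

The fixed space of $\mathrm{Ad}_w$ has dimension at least $r$. The summand $\mathfrak t$ contributes nothing, and each orbit contributes at most one dimension. So each contributes exactly one, which gives (3). ∎

## 4. Proof of Theorem A

Here $\Gamma=SL(2,\mathbb Z)$, generated by the twists $\tau_b[A,B]=[AB,B]$ and $\tau_a[A,B]=[A,BA]$.

### 4.1 The base point

As in Gotô's proof that every element of $G$ is a commutator [Gt], choose $t\in T$ with $wtw^{-1}t^{-1}=c$. Put $\rho=[w,t]\in X_C$. For every weight $\lambda$,
$$\lambda(c)=(w^{-1}\lambda)(t)/\lambda(t).\tag{2}$$
Taking $\lambda=w\hat\alpha$ gives $\alpha(t)=(w\hat\alpha)(c)\neq1$, by genericity. So $t$ is regular. An element commuting with $t$ and $w$ therefore lies in $T$ and is killed by every root $\hat\alpha-w\hat\alpha$. Thus $\rho$ is good.

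The $T$-conjugates of $w$ fill $wT$. Hence $(x,\eta)\mapsto[e^xw,te^\eta]$, for $(x,\eta)\in\mathfrak m\times\mathfrak t$, is a chart of $G^2/G$ at $\rho$. In this chart the right-trivialized derivative of the commutator is
$$(x,\eta)\mapsto(1-\mathrm{Ad}_{wtw^{-1}})x+(w-1)\eta .$$
This is an isomorphism preserving each root space. The tangent space to $C$ is $(1-\mathrm{Ad}_c)\mathfrak g$. So $V=T_\rho X_C$ satisfies
$$V_{\mathbb C}=\bigoplus_{\alpha\in\Delta'}\mathbb Ce_\alpha,\qquad \Delta'=\{\alpha:\alpha(c)\ne1\}\neq\emptyset .$$

For a $w$-orbit $O$, put $O'=O\cap\Delta'$ and $V_O=\bigoplus_{\alpha\in O'}\mathbb Ce_\alpha$. Call $O$ a *block* if $O'\neq\emptyset$. A block is *real* if $O=-O$, and *complex* otherwise.

Near $\rho$, write points as $[A,e^\theta]$, with $\theta$ in an open alcove containing a logarithm $\theta_0$ of $t$. By Goldman's theorem, $y\cdot[A,e^\theta]=[Ay,e^\theta]$ is a Hamiltonian $T$-action with moment map $\theta$, for a suitable sign of $\omega$. Moreover $\tau_b(z)=e^{\theta(z)}\cdot z$.

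Write $y=w^{-1}\tilde yw\tilde y^{-1}$ with $\tilde y\in T$. Then $y$ fixes $\rho$ and acts on $V$ by $\mathrm{Ad}_{\tilde y}^{-1}$, which multiplies $e_\alpha$ by $\hat\alpha(y)$.

Let $J_\alpha$ be the quadratic Hamiltonian on $V$ whose flow multiplies $e_{\pm\alpha}$ by $e^{\pm is}$ and fixes the other root vectors. Then $J_{-\alpha}=-J_\alpha$. Up to sign, the $J_\alpha$ are the actions of a linear symplectic coordinate system on $V$, which we fix.

Take a $T$-equivariant Darboux chart $\kappa:(V,0)\to(X_C,\rho)$ with derivative the identity. In this chart
$$\theta=\theta_0+\mu,\qquad \mu=\sum_{\alpha\in\Delta'/\pm}J_\alpha\hat\alpha .$$
We use the scaling $\kappa_\varepsilon(z)=\kappa(\varepsilon z)$, with $\Omega=V$. Then
$$(\tau_b^k)_\varepsilon(z)=t^k\exp\big(k\varepsilon^2\mu(z)\big)\cdot z.\tag{3}$$

Let $m$ be the order of $w$ in $G$. Then $\tau_a^m$ fixes $\rho$, so $(\tau_a^m)_\varepsilon$ converges to its derivative at $\rho$.

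**Lemma 4.** *This derivative is $1+N$, where $N^2=0$ and $N$ preserves every $V_O$. On each block, $N$ has rank one and no zero entry in the basis $(e_\alpha)$. In particular $|O'|\ge2$.*

*Proof.* Let $\Pi=\frac1m\sum_{j=0}^{m-1}\mathrm{Ad}_w^j$. To first order in $x$, the map $\tau_a^m$ sends $(e^xw,t)$ to $(e^xw,\exp(m\,\mathrm{Ad}_t\Pi x)\,t)$.

Put $\xi=m(1-\mathrm{Ad}_t)^{-1}\mathrm{Ad}_t\Pi x\in\mathfrak m$. Conjugation by $e^{-\xi}$ returns the second entry to $t$ and replaces $x$ by $x-(1-\mathrm{Ad}_w)\xi$. Since $(1-\mathrm{Ad}_w)\Pi=0$, we get
$$N=-m(1-\mathrm{Ad}_w)(1-\mathrm{Ad}_t)^{-1}\Pi .$$
With $d_\alpha=(1-\alpha(t))^{-1}$, this reads
$$Ne_\beta=-\frac mh\sum_{\alpha\in O}(d_\alpha-d_{w^{-1}\alpha})e_\alpha\qquad(\beta\in O).$$
By (2), the coefficient of $e_\alpha$ is non-zero exactly when $\alpha\in O'$. The coefficients sum to zero, so $N^2=0$. ∎

All the maps $1+kN$, $k\in\mathbb Z$, are symplectic. So $N$ is the Hamiltonian vector field of a quadratic form $R$ on $V$.

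### 4.2 A linear Lie algebra

Let $\mathfrak l\subset\mathfrak{sp}(V_{\mathbb C})$ be the complex Lie algebra generated by the $T$-conjugates of $N$. It is normalized by $T$. It is also generated by the $T$-weight components of $N$. By $T$-invariance, $\omega$ identifies $V_{-O}$ with $V_O^*$.

**Lemma 5.** *If $O_1\ne O_2$ are blocks and $O_2'=O_1'+\chi$ for some vector $\chi$, then $O_2=-O_1$ and $|O_1'|=2$.*

*Proof.* If $C$ is regular, each $O_i'=O_i$ has sum zero. Then $\chi=0$, so the situation does not occur.

Now let $G=SU(n)$ and $c=\mathrm{diag}(c_i)$, with indices modulo $n$. The two orbits are $\{\epsilon_i-\epsilon_{i+k}\}$ and $\{\epsilon_i-\epsilon_{i+l}\}$, with $k\neq l$ both non-zero. Let $S=\{i:c_i\ne c_{i+k}\}$. For $i\in S$ write $\epsilon_i-\epsilon_{i+k}+\chi=\epsilon_{i'}-\epsilon_{i'+l}$. For distinct $i,j\in S$,
$$\epsilon_i+\epsilon_{j+k}-\epsilon_{i+k}-\epsilon_j=\epsilon_{i'}+\epsilon_{j'+l}-\epsilon_{i'+l}-\epsilon_{j'} .$$
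Neither side has a cancellation. Hence $i'\in\{i,j+k\}$ and $i'+l\in\{j,i+k\}$.

If $i'=i$, then $j=i+l$. Otherwise $j=i'-k$, and either $l=-k$ or $i=j+l$. In both cases $i$ determines $j$, so $|S|=2$.

It remains to treat $j=i+l$, after exchanging $i$ and $j$ if necessary. A cycle of translation by $k$ cannot contain exactly one element of $S$. So $i$ and $j$ lie on one cycle, of length $n'$ say, and $l=uk$ with $0<u<n'$. On this cycle $c$ takes one value on the arc $i+k,\dots,i+uk$ and a different value on the complementary arc. Translation by $l$ therefore changes the value at $2\min(u,n'-u)$ points of the cycle. Since $|O_2'|=2$, we get $l=\pm k$, hence $l=-k$. ∎

From now on, sums and products over blocks run over representatives modulo $O\sim-O$.

**Lemma 6.** $\displaystyle\mathfrak l=\bigoplus_{O\ \mathrm{complex}}\mathfrak{sl}(V_O)\ \oplus\bigoplus_{O\ \mathrm{real}}\mathfrak{sp}(V_O)$.

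*Proof.* Let $\mathfrak l_O$ be the image of $\mathfrak l$ in $\mathfrak{sl}(V_O)$, and write $N|_{V_O}=v\otimes f$. The weights of $V_O$ are distinct, and $v,f$ have no zero coordinate. So for $u\neq0$ we have $f(y^{-1}u)\ne0$ for a dense set of $y\in T$. The corresponding vectors $yv$ span $V_O$. Thus $\mathfrak l_O$ is irreducible.

An irreducible subalgebra of $\mathfrak{sl}(V_O)$ containing a nilpotent of rank one is $\mathfrak{sl}(V_O)$ or the Lie algebra of a symplectic form (Kazhdan–Margulis, Gabber, Beukers–Heckman; see [Ka, Ch. 1]). For a real block this gives $\mathfrak l_O=\mathfrak{sp}(V_O)$.

Suppose $V_{O_1}\cong V_{O_2}$ as $\mathfrak l$-modules. Then $T$ preserves the line $\mathrm{Hom}_{\mathfrak l}(V_{O_1},V_{O_2})$, so $O_2'$ is a translate of $O_1'$. By Lemma 5, a complex block is therefore self-dual only in dimension two. Hence $\mathfrak l_O=\mathfrak{sl}(V_O)$ for every complex block.

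Let $O_2\neq\pm O_1$. By Goursat's lemma, the image of $\mathfrak l$ in $\mathfrak l_{O_1}\oplus\mathfrak l_{O_2}$ is everything or the graph of an isomorphism. An isomorphism between these algebras carries the defining module to the defining module or its dual. This would give $V_{O_1}\cong V_{\pm O_2}$, contradicting Lemma 5.

Finally, a subalgebra of a sum of simple Lie algebras that surjects onto each factor and each pair of factors is the whole sum (Ribet's lemma; see [Ka, §1.8]). ∎

### 4.3 An integrable quartic

Put $P_0=\frac12|\mu|^2$.

**Lemma 7.** *The $\mathfrak l$-module of quartic forms generated by $P_0$ contains a real positive definite quadratic form $P$ in the variables $J_\alpha$, $\alpha\in\Delta'/\pm$.*

*Proof.* The module is invariant under $\prod SL(V_O)\times\prod Sp(V_O)$. On a complex block, $J_\alpha=x_\alpha y_\alpha$, where $x_\alpha$ and $y_\alpha$ are dual coordinates on $V_O$ and $V_{-O}$, paired by a multiple of $\omega$. So the group contains elements exchanging any two $J_\alpha$ of a complex block. It also contains elements changing the sign of any one $J_\alpha$ of a real block.

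Let $P_1$ be the sum of $P_0$ and its images under all these transpositions and sign changes. It is positive semidefinite in $J$. If $P_1(J)=0$, then $\mu$ vanishes at $J$ and at each of these images of $J$. Subtracting gives $(J_\alpha-J_\beta)(\hat\alpha-\hat\beta)=0$ within complex blocks, and $J_\alpha\hat\alpha=0$ on real blocks. So $J$ is constant on each complex block and zero on each real block.

For a complex block put $p_O=|O'|$ and $K_O=\sum_{O'}J_\alpha$, and let $a_O$ be the mean of the $\hat\alpha$, $\alpha\in O'$. The averages of $J_\alpha$ and $J_\alpha J_\beta$ over $SU(p_O)\subset SL(V_O)$ are
$$\frac{K_O}{p_O}\qquad\text{and}\qquad\frac{(1+\delta_{\alpha\beta})K_O^2}{p_O(p_O+1)} .$$
Indeed, on the Zariski dense set $y=\bar x$ these are the usual moments of a sphere. Hence the average of $P_0$ over $\prod SU(p_O)$ is
$$P_2=\frac12\Big|\mu_{\rm real}+\sum_OK_Oa_O\Big|^2+\sum_O\frac{\sum_{\alpha\in O'}|\hat\alpha-a_O|^2}{2p_O(p_O+1)}K_O^2 .$$
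Here the sums run over complex blocks, and $\mu_{\rm real}$ is the part of $\mu$ coming from real blocks. The last coefficients are positive because $p_O\ge2$. So $P_2\geq0$, and $P_2=0$ forces every $K_O=0$. Therefore $P=P_1+P_2$ is positive definite. ∎

### 4.4 Reaching the quartic

**Lemma 8.** *Some reachable function agrees with $P$ on an annulus $\mathcal A\subset\mathbb B$.*

*Proof.* The flow of $P_0$ is $z\mapsto\exp(s\mu(z))\cdot z$. The integers $k$ for which $t^k$ lies in a given neighbourhood of $1$ have bounded gaps. Choosing such a $k$ within bounded distance of $s\varepsilon^{-2}$ in (3) shows that $P_0$ is reachable.

The linear maps $1+kN$, $k\in\mathbb Z$, are approximable. So if $H$ is a reachable polynomial, then so is $H\circ(1+kN)$. This expression is polynomial in $k$, and its linear coefficient $\pm\{R,H\}$ is reachable by Lemma 1. Let $\mathcal L'\subset\mathcal L(\Gamma)$ be the closure of the reachable polynomials. It is a Lie algebra that contains $P_0$ and is stable under $\{R,\cdot\}$.

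Decompose $R=\sum R_\lambda$ into $T$-weight components. Here $\lambda$ runs over the finite set $\{\hat\alpha-\hat\beta:\alpha,\beta\in\Delta'\}$, labelled so that $\{P_0,R_\lambda\}=i\langle\lambda,\mu\rangle R_\lambda$. Repeated brackets with $P_0$ give
$$\sum_\lambda f(\langle\lambda,\mu\rangle)R_\lambda\in\mathcal L'_{\mathbb C}\tag{4}$$
for every polynomial $f$ with $f(0)=0$. By closedness, (4) holds for every smooth $f$ with $f(0)=0$.

The functions $\langle\lambda,\mu\rangle$ are distinct linear forms in $J$, because the $\lambda$ lie in the span of the $\hat\alpha$, $\alpha\in\Delta'$. Choose a thin annulus $\mathcal A\subset\mathbb B$ on which their ranges are pairwise disjoint.

Let $\mathcal E$ be the space of complex polynomials that agree on $\mathcal A$ with an element of $\mathcal L'_{\mathbb C}$. It is a Lie algebra that contains $P_0$ and is stable under $\{R,\cdot\}$. Bump functions in (4) show that $R_\lambda\in\mathcal E$ for $\lambda\neq0$. Hence $\mathcal E$ is stable under bracket with every $R_\lambda$, including $R_0=R-\sum_{\lambda\neq0}R_\lambda$. So $\mathcal E$ is an $\mathfrak l$-module, and $P\in\mathcal E$ by Lemma 7. Take real parts. ∎

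### 4.5 Conclusion

Let $H$ be given by Lemma 8. Choose $s>0$ so small that $\Phi=\varphi_H^s$ is defined on $\mathbb B$. On $\mathcal A$ it is the twist map of $sP$. Let $\mathcal U$ be an open neighbourhood of $\Phi$ given by Lemma 2.

For $k\geq5$ put $u_1=\tau_b^k$ and $u_2=\tau_a^m\tau_b^k\tau_a^{-m}$. Their rescalings converge to the linear maps $t^k$ and $(1+N)t^k(1-N)$. Fix $k$ with $t^k$ sufficiently close to $1$. Since $\Phi$ is approximable, for small $\varepsilon$ there is $\psi\in\Gamma$ such that the rescalings of
$$\psi,\quad u_1\psi,\quad u_2\psi,\quad u_1u_2\psi$$
all lie in $\mathcal U$. All four elements have KAM tori.

One of them is hyperbolic. Write $u_i=1+kn_i$, where $n_1,n_2$ are non-zero nilpotent integer matrices with different kernels. Suppose $|\mathrm{tr}\,\psi|\le2$. If some $\mathrm{tr}(n_i\psi)\neq0$, then $|\mathrm{tr}(u_i\psi)|\ge k-2>2$. Otherwise $\psi$ preserves both kernels, which are rational lines, so $\psi=\pm1$. Then $|\mathrm{tr}(u_1u_2\psi)|=|2+k^2\mathrm{tr}(n_1n_2)|>2$.

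Finally, let $C$ be regular. Near $\rho$, the spaces $X_{C'}$ form a smooth family of symplectic manifolds, by the chart of §4.1. Darboux's theorem with parameters extends $\kappa$ to a smooth family of charts. Fix a small $\varepsilon$ and the hyperbolic element just found. Its expression in the rescaled chart depends continuously on $C'$, so it stays in $\mathcal U$ for $C'$ near $C$. This proves Theorem A. ∎

## 5. Proof of Theorem B

### 5.1 Scaling along a handlebody

Let $\Sigma_g$ bound a handlebody with fundamental group $F_g$. A *meridian* is an essential simple closed curve of $\Sigma_g$ that is trivial in $F_g$. Let $\Gamma$ be the group generated by Dehn twists about meridians.

The good classes of representations of $F_g$ form a submanifold $Y\subset X(\Sigma_g,G)$ of half the dimension. It is Lagrangian, since the cup product on it factors through $H^2(F_g)=0$.

For a small coordinate ball $U\subset Y$, Weinstein's theorem gives a symplectic embedding $\kappa$ of a neighbourhood of the zero section of $T^*U$, extending the inclusion of $U$. We use
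$$\Omega=T^*U,\qquad\kappa_\varepsilon(q,p)=\kappa(q,\varepsilon p).$$

For a meridian $\gamma$, the function $H_\gamma=\frac12|\log\rho(\gamma)|^2$ is smooth near $Y$. By Goldman's theorem, its time-one map there is the Dehn twist $\tau_\gamma^{\pm1}$. It vanishes to second order on $Y$, so
$$H_\gamma\circ\kappa=Q_\gamma(q,p)+O(|p|^3),$$
where $Q_\gamma$ is a fibrewise quadratic function on $T^*Y$, independent of $\kappa$.

The map $(\tau_\gamma^{\pm k})_\varepsilon$ is the time-$k\varepsilon$ map of $\varepsilon^{-2}H_\gamma\circ\kappa_\varepsilon$, and this function converges to $Q_\gamma$. Taking $k=\lfloor s/\varepsilon\rfloor$, and also taking $k$ fixed, gives
$$Q_\gamma\in\mathcal L(\Gamma),\qquad\text{and}\qquad \psi_\varepsilon\to\mathrm{id}\ \text{ for each fixed }\psi\in\Gamma.\tag{5}$$
Let $\mathcal Q$ be the real span of the $Q_\gamma$.

Given a basis $b_1,\dots,b_g$ of $F_g$, put $B_i=\rho(b_i)$ and write variations as $\delta B_i=B_i\xi_i$. A covector on $Y$ is a form $\sum\langle p_i,\xi_i\rangle$ with
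$$\sum_i(\mathrm{Ad}_{B_i}-1)p_i=0.\tag{6}$$

**Lemma 9.** *For every basis and every $i$, we have $\frac12|p_i|^2\in\mathcal Q$. In particular $\mathcal Q$ contains a positive definite element.*

*Proof.* Handlebody homeomorphisms realize all of $\mathrm{Out}(F_g)$ [Gr]. So we may assume that $b_i$ is part of a standard system $a_i,b_i$ of generators of $\pi_1\Sigma_g$, with the $a_i$ meridians.

At a point of $Y$, the quadratic part of $H_{a_i}$ on a cocycle $u\in Z^1(\pi_1\Sigma_g,\mathfrak g)$ is $\frac12|u(a_i)|^2$. The tangent vector $\xi$ to $Y$ is Poincaré dual to the twisted cycle $\sum a_i\otimes\xi_i$. Hence $\omega(u,\xi)=\pm\sum\langle u(a_i),\xi_i\rangle$, that is, $p_i=\pm u(a_i)$. ∎

Fix an alcove. If $\rho(b)$ is regular, it is conjugate to a unique $e^\theta$ with $\theta$ in the alcove, and we put $\lambda_{b,\alpha}=\alpha(e^\theta)$. Suppose the numbers $\lambda_\alpha=\lambda_{b_1,\alpha}$ are distinct.

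Put $D=\mathrm{Ad}_{B_1}$. Split $p_2=p_2^0+p_2^\perp$ along $\ker(D-1)$ and its orthogonal complement, and set
$$v=(D-1)^{-1}p_2^\perp,\qquad F_\alpha=\langle p_1-v,v_\alpha\rangle .$$
Here $v_\alpha$ is the component of $v$ in the $\lambda_\alpha$-eigenspace of $D$. The $F_\alpha$ are smooth complex functions on an open part of $T^*Y$, quadratic in $p$.

Replace $b_2$ by $b_2b_1^{-k}$ in the basis. For $k\geq0$ the chain rule shows that $p_1$ is replaced by
$$p_1+\sum_{j=0}^{k-1}D^jp_2=p_1-v+kp_2^0+D^kv .$$
The right-hand expression is valid for all $k\in\mathbb Z$. By Lemma 9, $\mathcal Q$ contains
$$Q_k=\tfrac12|p_1-v+kp_2^0|^2+\tfrac12|v|^2+\sum_\alpha\lambda_\alpha^kF_\alpha .\tag{7}$$

### 5.2 A generic point of $Y$

An element of $F_g$ is *primitive* if it belongs to a basis. For primitive $b$, consider the covectors $d\arg\lambda_{b,\alpha}\in T_q^*Y$. Call two such covectors $\sigma,\nu$ *adjacent* if $Q(\sigma,\nu)\neq0$ for some $Q\in\mathcal Q$. Here $Q(\cdot,\cdot)$ is the Hessian of $Q$ on the fibre.

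**Lemma 10.** *For almost every $\rho\in G^g$, the class $q=[\rho]$ lies in $Y$ and has the following properties.*

1. *For each primitive $b$, the element $\rho(b)$ generates a dense subgroup of a maximal torus.*
2. *For each basis and each root, $F_\alpha$ is not identically zero on $T_q^*Y$.*
3. *Some finite set $S$ of covectors $d\arg\lambda_{b,\alpha}$ spans $T_q^*Y$ and is connected under adjacency.*

*Proof.* The group $\mathrm{Aut}(F_g)$ is countable and preserves Haar measure on $G^g$. So (1) is clear, and it suffices to check (2) for one basis. Conjugate so that $B_1\in T$. We use repeatedly that a non-zero analytic function on a connected manifold is non-zero almost everywhere.

Only finitely many proper subalgebras of $\mathfrak g$ contain $\mathfrak t$, and almost no $B_2$ normalizes one of them. So $\langle B_1,B_2\rangle$ is almost surely dense in $G$. In particular $q\in Y$.

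*Proof of (2).* Take $p_i=0$ for $i\geq3$. Let $M(B_2):\mathfrak g\to\mathfrak t$ be $1-\mathrm{Ad}_{B_2}$ followed by orthogonal projection. Equation (6) can be solved for $p_1$ exactly when $p_2\in\ker M(B_2)$. In that case $(D-1)(p_1-v)=p_2^0-\mathrm{Ad}_{B_2}p_2$. So $F_\alpha$ is a non-zero multiple of
$$\big\langle(\mathrm{Ad}_{B_2}p_2)_{-\alpha},(p_2)_\alpha\big\rangle.\tag{8}$$

Fix $p^*\in\mathfrak m$ with all root components non-zero. Let $p_2$ be $\det(MM^*)$ times the orthogonal projection of $p^*$ to $\ker M$. This vector is polynomial in the entries of $M$, so (8) becomes analytic in $B_2$. At $B_2=w$ the map $M$ is onto with kernel $\mathfrak m$, and (8) is non-zero. This proves (2).

*Spanning.* Suppose a tangent vector is killed by the covectors attached to the primitive elements
$$b_1,\qquad b_2b_1^k\ \ (k\in\mathbb Z),\qquad b_iu\ \ (i\ge3,\ u\in\langle b_1,b_2\rangle).\tag{9}$$
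It then fixes their conjugacy classes to first order. Represent it by $\delta B_1=0$ and $\delta B_i=\zeta_iB_i$.

By density of $\langle B_1\rangle$ in $T$, the vector $\zeta_2$ is orthogonal to $\nabla f(B_2y)$ for all $y\in T$ and all analytic class functions $f$. At a regular element, such gradients span the Lie algebra of the centralizer. For $B_2=w$, the elements $wy$ are the $T$-conjugates of $w$, so the gradients span $\mathfrak m$ by Lemma 3(3).

Hence, for almost every $B_2$, their orthogonal complement has dimension at most $r$. It contains $(1-\mathrm{Ad}_{B_2})\mathfrak t$, which has dimension $r$ at $w$ and so almost everywhere. After an infinitesimal conjugation by $\mathfrak t$, we may therefore assume $\zeta_2=0$.

For $i\ge3$, density of $\langle B_1,B_2\rangle$ now makes $\zeta_i$ orthogonal to $\nabla f(B)$ for all $B\in G$. So $\zeta_i=0$, and the covectors span.

*Connectedness.* Take $Q=\frac12|p_1|^2$. On the covectors attached to $(b_1,\alpha)$ and $(b_1,\beta)$, it takes the value $\langle\alpha,\beta\rangle$. Since $\Delta$ is irreducible, the covectors attached to any one primitive element form a connected set.

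Let $u\in\langle b_2,\dots,b_g\rangle$, and let $f$ be a non-constant analytic class function. Then
$$Q\big(d\,f(\rho(b_1)),d\,f(\rho(ub_1))\big)=\langle\nabla f(B_1),\nabla f(\rho(u)B_1)\rangle .$$
This analytic function on $G^g$ is not identically zero: take $B_2=\dots=B_g=1$. So, almost surely, some covector attached to $b_1$ is adjacent to one attached to $ub_1$.

The same holds with any $b_i$ in place of $b_1$, and conjugate elements have the same covectors. This joins each element of (9) to some $b_i$, and joins $b_i$ to $b_1$ through $b_ib_1$. Choose finitely many spanning covectors and add paths connecting them. ∎

### 5.3 Every quartic jet is reachable

Fix such $q$ and $S$. For each $\sigma=d\arg\lambda_{b,\alpha}\in S$, choose a basis beginning with $b$, and put
$$F=F_\alpha,\qquad \ell=\arg\big(\lambda_{b,\alpha}/\lambda_{b,\alpha}(q)\big).$$

Choose $U\ni q$ so small that, for each of these finitely many $b$, the sets $\lambda_{b,\beta}(U)$, $\beta\in\Delta$, lie in disjoint closed arcs avoiding $1$. Choose $z\in T_q^*Y$ at which all the functions $F$ are non-zero. Write $\mathcal L=\mathcal L(\Gamma)\otimes\mathbb C$.

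If a Laurent polynomial $f=\sum f_kX^k$ is divisible by $(X-1)^3$, then (5) and (7) give
$$\sum_kf_kQ_k=\sum_\beta f(\lambda_\beta)F_\beta\in\mathcal L .$$
Every smooth function on the circle that vanishes near $1$ is a $C^\infty$ limit of such $f$. Since $\mathcal L$ is closed,
$$\ell^jF\in\mathcal L\qquad(j\ge0).\tag{10}$$

Let $E=T_z^*\Omega\otimes\mathbb C$, and let $\Lambda\subset E$ be the Lagrangian subspace pulled back from $Y$. It is spanned by $S$. Let $\mathrm{gr}_j\subset\mathrm{Sym}^jE$ consist of the degree-$j$ Taylor terms of those elements of $\mathcal L$ that vanish to order at least $j$ at $z$. Then $\{\mathrm{gr}_2,\mathrm{gr}_j\}\subset\mathrm{gr}_j$.

**Proposition 11.** *$\mathrm{gr}_2=\mathrm{Sym}^2E$ and $\mathrm{gr}_4=\mathrm{Sym}^4E$. The same holds with $\Gamma$ replaced by any of its derived subgroups.*

*Proof.* By (10), $\sigma^j\in\mathrm{gr}_j$ for all $\sigma\in S$.

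Fix $\sigma\in S$ and $Q\in\mathcal Q$, and let a dot denote $\{Q,\cdot\}$. Put $a=\dot\ell(z)$, $\ell_1=\dot\ell-a$ and $\sigma'=d_z\ell_1$. For $\nu\in\Lambda$ we have $\{\sigma',\nu\}=\pm Q(\sigma,\nu)$. The following functions lie in $\mathcal L$:
$$\begin{aligned}
H_1&=\{Q,\ell F\}-aF=\ell_1F+\ell\dot F,\\
H_2&=\{Q,\ell^2F\}-2a\ell F=2\ell\ell_1F+\ell^2\dot F,\\
H_3&=\{Q,H_2\}-2aH_1-2\ddot\ell(z)\ell F\\
&=2\ell_1^2F+\ell\big(2(\ddot\ell-\ddot\ell(z))F+4\ell_1\dot F+\ell\ddot F\big).
\end{aligned}$$
Both $H_2$ and $H_3$ vanish to second order at $z$. Since $F(z)\neq0$, they show that
$$\sigma\sigma'\in\mathrm{gr}_2,\qquad \sigma'^2+\sigma e\in\mathrm{gr}_2\ \text{ for some }e\in E.\tag{11}$$

*Step 1: $\mathrm{Sym}^2\Lambda\subset\mathrm{gr}_2$.* For $\nu_1,\nu\in\Lambda$,
$$\{\sigma\sigma',\nu_1\nu\}=\pm\sigma\big(Q(\sigma,\nu_1)\nu+Q(\sigma,\nu)\nu_1\big).$$
We prove $\sigma\nu\in\mathrm{gr}_2$ for $\sigma,\nu\in S$ by induction on their distance in $S$. Distance zero is known. Otherwise let $\nu_1$ be a neighbour of $\sigma$ closer to $\nu$, and choose $Q$ with $Q(\sigma,\nu_1)\neq0$. Either $\nu_1=\nu$ or $Q(\sigma,\nu)=0$. In both cases the bracket is a non-zero multiple of $\sigma\nu$.

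*Step 2: $\Lambda\cdot E\subset\mathrm{gr}_2$.* Now take $Q$ positive definite. Then each $\{\sigma',\cdot\}$ is a non-zero functional on $\Lambda$, and the $\sigma'$ span $E/\Lambda$. Modulo $\mathrm{Sym}^2\Lambda$,
$$\{\sigma'^2+\sigma e,\nu_1\nu\}\equiv2\sigma'\big(\{\sigma',\nu_1\}\nu+\{\sigma',\nu\}\nu_1\big).$$
These expressions span $\sigma'\Lambda$. Letting $\sigma$ vary proves the claim.

*Step 3.* By (11) and Step 2, $\sigma'^2\in\mathrm{gr}_2$. For $\nu\in\Lambda$ and $e'\in E$, we have $\{\sigma'^2,\nu e'\}\equiv2\{\sigma',\nu\}\sigma'e'$ modulo $\Lambda\cdot E$. Hence $\sigma'E\subset\mathrm{gr}_2$, and so $\mathrm{gr}_2=\mathrm{Sym}^2E\cong\mathfrak{sp}(E)$.

The $\mathfrak{sp}(E)$-module $\mathrm{Sym}^4E$ is irreducible, and $\mathrm{gr}_4$ is a submodule containing $\sigma^4$. So $\mathrm{gr}_4=\mathrm{Sym}^4E$.

The last assertion follows by induction from Lemma 1, since $\{\mathrm{Sym}^2E,\mathrm{Sym}^jE\}$ spans $\mathrm{Sym}^jE$ for $j=2,4$. ∎

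### 5.4 Obtaining a pseudo-Anosov class

The next lemma is a standard argument in the style of Abels–Margulis–Soifer [AMS].

**Lemma 12.** *Each derived subgroup $\Gamma^{(k)}$ contains a finite set $\mathcal F$ such that, for every mapping class $\psi$, some $f\psi$ with $f\in\mathcal F$ is pseudo-Anosov.*

*Proof.* A $\Gamma$-invariant multicurve must be disjoint from every meridian. Take a pants decomposition by meridians whose dual graph has no loops. Then the multicurve consists of pants curves. But each pants curve lies in a four-holed sphere all of whose essential curves are meridians, and some of these cross it. So $\Gamma$ is irreducible.

The group $\Gamma$ also contains $\mathbb Z^2$, so it is not virtually cyclic. An irreducible subgroup that is not virtually cyclic contains two independent pseudo-Anosov classes [MP, Iv].

The curve graph is $\delta$-hyperbolic, and independent pseudo-Anosov classes act on it as independent loxodromics [MM, Kl]. High powers of them generate a Schottky group. Hence $\Gamma^{(k)}$ contains loxodromics $f_1,f_2,f_3$ with six distinct endpoints.

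Fix a vertex $o$, and write $(\cdot|\cdot)$ for the Gromov product at $o$. After passing to high powers, there is $K$ such that the six points $f_i^{\pm1}o$ have pairwise products at most $K$, and lie at distance more than $L=2K+4\delta+1$ from $o$.

Suppose $d(o,\psi o)>L$. At most one $i$ has $(\psi o|f_i^{-1}o)>K+\delta$, and at most one has $(\psi^{-1}o|f_io)>K+\delta$. Let $f=f_i$ for a remaining index. The sequence
$$o,\ fo,\ f\psi o,\ f\psi fo,\ \dots$$
has steps longer than $L$. At each interior point, the Gromov product of its two neighbours is at most $K+\delta$. By the local-to-global lemma [GH, Ch. 5], its distance from $o$ grows linearly. Periodic and reducible classes have bounded orbits, so $f\psi$ is pseudo-Anosov.

If $d(o,\psi o)\le L$, first replace $\psi$ by $f_0\psi$, where $f_0\in\Gamma^{(k)}$ is fixed and $d(o,f_0o)>2L$. Thus $\mathcal F=\{f_i,f_if_0: i=1,2,3\}$ works. ∎

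### 5.5 Conclusion

Meridians have zero algebraic intersection with one another, so $\Gamma$ acts on $H_1(\Sigma_g)$ through an abelian group. Hence $\Gamma^{(k+1)}$ lies in the $k$-th derived subgroup of the Torelli group.

By Proposition 11, after taking real parts, there is $H\in\mathcal L(\Gamma^{(k+1)})$ with
$$H(z+x)=P(x)+O(|x|^5),\qquad P=\tfrac12\sum_jI_j^2 .$$

In the chart $x\mapsto z+\eta x$, the map $\varphi_H^{\eta^{-2}}$ is the time-one map of $\eta^{-4}H(z+\eta x)$. As $\eta\to0$, it converges on $\mathbb B$ to the twist map $\varphi_P^1$. Fix $\eta$ so small that it lies in an open neighbourhood $\mathcal U$ of $\varphi_P^1$ given by Lemma 2.

The map $\varphi_H^{\eta^{-2}}$ is approximable by elements of $\Gamma^{(k+1)}$. By (5), $f_\varepsilon\to\mathrm{id}$ for each $f$ in the finite set $\mathcal F\subset\Gamma^{(k+1)}$ of Lemma 12. So for small $\varepsilon$ there is $\psi\in\Gamma^{(k+1)}$ such that every $(f\psi)_\varepsilon$, $f\in\mathcal F$, lies in $\mathcal U$ when read in this chart. All these classes have KAM tori, and one of them is pseudo-Anosov. This proves Theorem B. ∎
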